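\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\A}{\mathcal A}
\newcommand{\T}{\mathcal T}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\holim}{\operatorname*{holim}}
\begin{document}
\title{On Dyer--Lashof operations in complex bordism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Which operations act on the complex bordism of an infinite loop space, and what relations hold among them? For mod $p$ homology the answer is due to Kudo--Araki and Dyer--Lashof (see \cite{CLM}). The operations $\beta^\varepsilon Q^j$ satisfy the Adem relations, which are quadratic, and an excess condition; subject to these they generate $H_*(QX)$ freely. McClure treated $K$-theory \cite[Ch.~IX]{BMMS}, and Bisson and Joyal treated unoriented bordism \cite{BJ}.

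For theories of higher height, Kashiwabara \cite{K} reported the expectation that relations of length $n$, independent of the shorter ones, should occur at height $n$. His approach avoids such relations by working in cohomology.

\begin{theorem}[{\cite[Th.~0.13]{K}}]\label{kash}
Let $X$ be a $(-1)$-connected spectrum of finite type with cells in even degrees. Then the $p$-complete unstable algebra $BP^*(\Omega^\infty X)$ is the destabilization of $BP^*(X)$. In particular it depends only on $BP^*(X)$ with its stable operations.
\end{theorem}

Since then Rezk \cite{Re}, building on Strickland \cite{S1}, has shown that the ring of power operations in Morava $E$-theory is quadratic and Koszul, and Kuhn \cite{Ku} has computed the Morava $K$-theory of many infinite loop spaces. Complex bordism \emph{homology} has remained out of reach. The groups $MU_*(QS^n)$ consist mostly of torsion, in which all heights appear together. The one basic calculation available concerns elementary abelian groups.

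Let $v_j\in MU_*$ be the coefficient of $x^{p^j}$ in the $p$-series. Put $I_k=(v_0,\dots,v_{k-1})$ and $\Lambda_k=MU_*/I_k$, and fix homogeneous representatives in $MU_*$ for the homogeneous elements of $\Lambda_k$, with $0$ representing $0$.

\begin{definition}
A family $\{m_\alpha\}$ in a graded topological $MU_*$-module is a \emph{basis modulo $I_k$} if every homogeneous element is uniquely a convergent sum $\sum c_\alpha m_\alpha$ in which the $c_\alpha$ are chosen representatives.
\end{definition}

\begin{theorem}[\cite{JW}]\label{jw}
Let $N_k$ be the $k$-fold tensor power of $\widetilde{MU}_*(B\Z/p)$ over $MU_*$. The external product $N_k\to MU_*(B(\Z/p)^k)$ is injective, and the products of lens spaces form a basis of $N_k$ modulo $I_k$.
\end{theorem}

In this paper we determine the stable Dyer--Lashof operations in complex bordism and all their relations, and we find the excess condition that they obey. We use the notion of stable operation of Glasman and Lawson \cite{GL}. For $G\subset\Sigma_m$ write $D_GY=(Y^{\wedge m})_{hG}$, and let $\bar\rho$ be the reduced real permutation representation. Then $\Sigma^{-n}D_GS^n$ is the Thom spectrum $BG^{n\bar\rho}$, which maps to $BG^{(n+1)\bar\rho}$.

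\begin{definition}
For a commutative ring spectrum $R$, put
\[
T_R(G)=\pi_*\holim_{n\to-\infty}R\wedge BG^{n\bar\rho}.
\]
The elements of $T_R(\Sigma_m)$ are the \emph{stable operations of weight $m$}.
\end{definition}

These act naturally on the underlying spectrum of every commutative $R$-algebra, and so on the $R$-homology of every infinite loop space. For $R=H\F_p$ they form a completion of the classical algebra of generalized Dyer--Lashof operations \cite{GL}. Our starting point is the case of the sphere spectrum $\Sph$. In the next theorem the first assertion is the Segal conjecture for groups of prime order.

\begin{theorem}\label{sphere}
$T_\Sph(\Sigma_p)$ is free over $\pi_*\Sph^\wedge_p$ on one operation $\delta$ of degree $-1$. For $k\ge2$ we have $T_\Sph(\Sigma_{p^k})=0$. In particular $\delta^2=0$.
\end{theorem}

For $R=MU$ the Euler class $e$ of $\bar\rho\otimes\mathbb C$ acts invertibly on $T_R(G)$ by cap product, and this produces many more operations.

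\begin{definition}
Put $\A_k=T_{MU}(\Sigma_{p^k})$ and $q^j=e^{-j}\cap\delta\in\A_1$ for $j\in\Z$, so that $|q^j|=2j(p-1)-1$. For $J=(j_1,\dots,j_k)$ put $q^J=q^{j_1}\cdots q^{j_k}$. We call $J$ \emph{admissible} if $j_i<pj_{i+1}$ for all $i$. Its \emph{excess} is
\[
\ex(J)=2j_1-|q^{j_2}|-\dots-|q^{j_k}|.
\]
\end{definition}

The operation $q^j$ lifts a nonzero multiple of $\beta Q^j$. Our first main result is the following.

\begin{theorem}\label{basis}
There are no stable operations for $MU$ in a weight $m>1$ which is not a prime power. For $k\ge1$, the admissible $q^J$ of length $k$ form a basis of $\A_k$ modulo $I_k$. As an $MU_*$-module,
\[
\A_k\cong\Big(\varprojlim\,\big(N_k\xleftarrow{\ e\ }N_k\xleftarrow{\ e\ }\cdots\big)\Big)_{GL_k(\F_p)} .
\]
\end{theorem}

Thus length $k$ corresponds to height $k$. To state the relations, let $W_k\subset\Sigma_{p^k}$ be the $k$-fold wreath power of $\Sigma_p$, and put $\T_k=T_{MU}(W_k)$. Each sequence $J$ gives a \emph{word} $q^{\circ J}=q^{j_1}\circ\dots\circ q^{j_k}\in\T_k$, which maps to $q^J$. Let $c\in MU^*(B\Sigma_{p^2})$ be the Chern class $c_{p^2-p}(\bar\rho\otimes\mathbb C)$, and put
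\[
r_{a,b}=e^ac^b\cap(\delta\circ\delta)\in\T_2\qquad(a\in\Z,\ b\ge0).
\]

\begin{theorem}\label{rel}
The words form a basis of $\T_k$ modulo $I_k$. The map $\T_k\to\A_k$ is onto, and its kernel is the closed submodule generated by the elements $q^{\circ J}\circ r_{a,b}\circ q^{\circ J'}$.
\end{theorem}

So the stable relations are quadratic, and all of them come from $\delta^2=0$ by capping with Chern classes. This lifts to $MU$ the invariant-theoretic form of the Adem relations due to M\`ui \cite{Mu} and Singer \cite{Si}.

Long relations do occur, but they are unstable. Let $\iota\in MU_n(QS^n)$ be the fundamental class. For admissible $J$, the class $q^J\iota$ is nonzero exactly when $\ex(J)>n$, and it is then detected in mod $p$ homology. One might expect these classes to form a basis modulo $I_k$. In fact the correct bound on the excess grows with the length.

\begin{theorem}\label{unst}
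Let $p$ and $n\ge1$ be odd, and let $k\ge1$. Consider the quotient of $\A_k\iota\subset MU_*(QS^n)$ by its $v_k$-power torsion. The classes $q^J\iota$, with $J$ admissible of length $k$ and
\[
\ex(J)\ge n+k,
\]
form a basis of this quotient modulo $I_k$. If $J$ is admissible and $n<\ex(J)<n+k$, then the image of $q^J\iota$ in mod $p$ homology is also the image of a $v_k$-power torsion class in $\A_k\iota$.
\end{theorem}

Since $\ex(J)\equiv k-1\pmod 2$, the second case occurs exactly for $k\ge3$. For example,
\[
q^{2p^2-p-1}q^{2p-1}q^2\iota\in MU_*(QS^1)
\]
is nonzero. It lies below the lowest degree of the basis, so a power of $v_3$ kills it.

Finally, Kashiwabara remarks that the mod $p$ cohomology of many of the spaces in Theorem \ref{kash} is unknown. The operations of length three show that it cannot be recovered from his answer.

\begin{theorem}\label{nogo}
Let $p$ be odd. There are $(-1)$-connected spectra $X$ and $X'$ of finite type, with cells in even degrees, such that $MU_*(X)\cong MU_*(X')$ as comodules, while $\Omega^\infty_0X$ and $\Omega^\infty_0X'$ have different mod $p$ Betti numbers. By Theorem \ref{kash}, the unstable algebras $BP^*(\Omega^\infty X)$ and $BP^*(\Omega^\infty X')$ are isomorphic.
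\end{theorem}

These results do not determine the whole of $MU_*(QS^n)$. We do not treat products, or classes that are not values of stable operations, and we do not find the structure of the torsion in Theorem \ref{unst}.

Our conventions are as follows. $H$ denotes mod $p$ homology or cohomology. After Lemma \ref{tower} everything is localized at $p$, and $T(G)$ means $T_{MU}(G)$. Duals, limits and closures are taken in each degree separately. In the main text $p$ is odd. Theorems \ref{sphere}, \ref{basis} and \ref{rel} also hold for $p=2$, as explained in the appendix.

Section 1 recalls what we need about extended powers and modular invariants. Section 2 computes $T(V)$ for an elementary abelian group $V$, and Section 3 passes from $V$ to $W_k$ and $\Sigma_{p^k}$. Section 4 proves Theorems \ref{sphere}, \ref{basis} and \ref{rel}. Section 5 proves Theorem \ref{unst} using generalized characters, and Section 6 proves Theorem \ref{nogo}.

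\section{Preliminaries}

In this section $R$ is $\Sph$, $MU$ or $H\F_p$. We call $R_*(BG^{n\bar\rho})$ \emph{level $n$}, and we write $t_n$ for the component of $t\in T_R(G)$ there.

\begin{lemma}\label{tower}
Let $G\subset\Sigma_m$ with $m>1$. Then $T_R(G)$ is the inverse limit of its levels. It vanishes if $G$ is intransitive or if $m$ is not a prime power. If $m=p^k$, it is a pro-$p$ group in each degree, and it is unchanged when the levels are localized or completed at $p$.
\end{lemma}

\begin{proof}
If $G$ is intransitive, then $S^0\to S^{\bar\rho}$ is equivariantly null, so the transition maps are null. In general, after localization at a prime $\ell$ the levels for $G$ are quotients of those for a Sylow $\ell$-subgroup. That subgroup is intransitive unless $m$ is a power of $\ell$. The levels are finitely generated in each degree. Hence the images of the transition maps are finite $p$-groups if $m=p^k$, and are zero if $m$ is not a prime power. In particular $\lim^1$ vanishes.
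\end{proof}

For $G'\subset G$ we have the inclusion $i_*:T_R(G')\to T_R(G)$ and the transfer $\tr$ in the other direction. The ring $R^*(BG)$ acts on $T_R(G)$ by cap products. These maps are continuous, and the projection and double coset formulas hold because they hold at each level.

For $R=MU$ or $H\F_p$, the Thom isomorphism identifies level $n+2$ with a suspension of level $n$, and $t_{n+2}$ with $e\cap t_n$. So $T_R(G)$ is the limit of $R_*(BG)$ under $e\cap$, and $T_H(G)$ is dual to $H^*(BG)[1/e]$.

A class $a\in\pi_nY$ in an $R$-module $Y$ induces a map from $R\wedge D_GS^n$ to the extended power of $Y$ over $R$. The image of $t_n$ under this map is $t(a)$. Taking for $a$ the components of $t'\in T_R(G')$ defines $t\circ t'\in T_R(G'\wr G)$. Its image under $i_*$ is the composite operation. Note that $q^j$ vanishes on classes of degree at least $2j$, by connectivity.

Let $\rho_i$ be the permutation representation of $W_k$ on its $p^i$ blocks of size $p^{k-i}$. Let $y_i$ be the Euler class of $(\rho_i-\rho_{i-1})\otimes\mathbb C$, so that $e=y_1\cdots y_k$. The following facts are classical.

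\begin{theorem}[{cf.\ \cite[Ch.~I]{CLM}, \cite[Ch.~IX]{BMMS}}]\label{class}
Consider the words $\beta Q^{j_1}\circ\dots\circ\beta Q^{j_k}$ in $T_H(W_k)$.
\begin{enumerate}
\item[(i)] A word is nonzero at level $n$ if and only if $2j_i>n+\sum_{l>i}|q^{j_l}|$ for all $i$. The words that are nonzero at level $n$ are linearly independent there, and finitely many of them lie below any given degree.
\item[(ii)] Up to a nonzero scalar, $y_i\cap$ lowers $j_i$ by $1$, lowers $j_l$ by $(p-1)p^{i-l-1}$ for $l<i$, and fixes the other indices.
\item[(iii)] The admissible words with $\ex(J)>n$ have linearly independent images in $H_*(B\Sigma_{p^k}^{n\bar\rho})$.
\item[(iv)] $\beta Q^0\beta Q^0=0$ in $T_H(\Sigma_{p^2})$.
\end{enumerate}
\end{theorem}

For (ii), recall that the operations are multiples of the classes $e_r\otimes a^p$ in the homology of an extended power. The class $y_1$ lowers $r$ by $2(p-1)$. For $i>1$ the class $y_i$ is the external $p$th power of the class $y_{i-1}$ for $W_{k-1}$, so it sends $e_r\otimes a^p$ to $e_r\otimes(y_{i-1}\cap a)^p$.

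Let $V=(\Z/p)^k\subset W_k$ act on itself by translation, the blocks being the cosets of a complete flag. Let $B\subset GL_k=GL_k(\F_p)$ be the stabilizer of the flag. Write
\[
H^*(BV)=P\otimes\Lambda(u_1,\dots,u_k),\qquad P=\F_p[x_1,\dots,x_k].
\]
Let $L$ be the product of one nonzero linear form from each line, so that $e$ restricts to $\pm L^{p-1}$. The element $\omega=u_1\cdots u_k/L$ is $GL_k$-invariant. The top exterior summand of $H^*(BV)$ is $\Omega=LP\omega$.

By the theorems of Dickson and M\`ui \cite{Mu}, \cite{Be}, we have $P^B=\F_p[y_1,\dots,y_k]$. The ring $\Delta=P^{GL_k}$ is polynomial on the Chern classes of $\bar\rho\otimes\mathbb C$ of degrees $2(p^k-p^i)$, $0\le i<k$; the one with $i=0$ is $e$. Replacing $e$ by $L$ gives polynomial generators of $P^{SL_k}$. For $k=2$, the class $c$ restricts to $\pm y_2\pm y_1^p$.

\begin{lemma}\label{inv}
\begin{enumerate}
\item[(i)] For any $\Gamma\subset GL_k$ the trace $P[1/e]\to P[1/e]^\Gamma$ is onto.
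\item[(ii)] $LP\cap\Delta[1/e]=e\Delta$.
\item[(iii)] If $1\le b\le p-1$, then $e^k\in\Tr_{GL_k}(L^bP)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $GL_k$ acts freely where $L\ne0$, which gives (i). Part (ii) holds because $\Delta/(e)$ embeds in $P/(x_1)$.

For (iii), let $\mathcal J$ be the Jacobian of the generators of $\Delta$. It is a semi-invariant which vanishes only where $L$ does. Comparing degrees, $\mathcal J=e^k/L$ up to a scalar. The module $P$ is free over $\Delta$, and $\mathcal J$ generates the different (see \cite[Ch.~3]{Be}). That is, $(f,h)\mapsto\Tr(fh/\mathcal J)$ is a perfect pairing $P\times P\to\Delta$.

Now $1,L,\dots,L^{p-2}$ is a $\Delta$-basis of $P^{SL_k}$, and $P$ is free over $P^{SL_k}$. So $L^{b-1}$ belongs to a $\Delta$-basis of $P$, and there is an $h$ with $\Tr(L^{b-1}h/\mathcal J)=1$.
\end{proof}

\section{Elementary abelian groups}

In this section we introduce a filtration that is used throughout the paper, and we compute $T(V)$. Let $M$ be a graded $MU_*$-module which is profinite in each degree, with continuous action. Let $F^sM$ be the closure of $MU_{\ge s}M$, and put $\bar M=M/F^1M$. Every continuous homomorphism respects this filtration.

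\begin{definition}
$M$ is \emph{free modulo $I_k$} if $\bigcap_sF^sM=0$ and multiplication induces an isomorphism $\Lambda_k\otimes\bar M\cong\gr M$.
\end{definition}

\begin{lemma}\label{free}
Let $M$ be free modulo $I_k$.
\begin{enumerate}
\item[(i)] Every continuous retract of $M$ is free modulo $I_k$.
\item[(ii)] Homogeneous elements whose images span a dense subspace of $\bar M$ generate a dense submodule of $M$.
\item[(iii)] If $\bar M=\prod\F_p\bar m_\alpha$ and all homogeneous sums $\sum c_\alpha m_\alpha$ converge, then $\{m_\alpha\}$ is a basis modulo $I_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from naturality. In (ii), the closed submodule $M'$ so generated satisfies $M'+F^sM=M$ for all $s$, so $M'=M$ by compactness. In (iii), choose the coefficients of degree $s=0,1,\dots$ in turn. At each step the isomorphism with $\gr^sM$ leaves exactly one choice.
\end{proof}

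Part (i) of the next proposition is the algebraic half of Theorem \ref{jw}. The proof uses the equations of Drinfeld level structures; compare \cite{Mi} and \cite{S3}.

\begin{proposition}\label{N}
\begin{enumerate}
\item[(i)] $N_k$ is free modulo $I_k$, and $\bar N_k\subset H_*(BV)$ is the dual of $\Omega$. Each element of $N_k$ is killed by a power of $I_k$, and $N_k$ has no $v_k$-torsion.
\item[(ii)] A fixed power of $e$ kills the kernel and the cokernel of $N_k\to MU_*(BV)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $A=MU_*[[x_1,\dots,x_k]]$ act on $U=\Sigma^kMU_*((\mathbb{C}P^\infty)^k)$. We filter both by the degree of the coefficients. Smashing together $k$ Gysin sequences gives a spectral sequence of $A$-modules with $k+1$ columns, converging to $MU_*(BV)$. Its $E^2$ term is the Koszul homology of $[p](x_1),\dots,[p](x_k)$ on $U$. The zeroth homology is $N_k$, and the edge map is the external product.

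Put
\[
m_i=\prod_{0\le a_l<p}\big(x_i+_F[a_1](x_1)+_F\dots+_F[a_{i-1}](x_{i-1})\big).
\]
We construct homogeneous $w_{i-1}\in MU_*[[x_1,\dots,x_i]]$ with constant term $v_{i-1}$ such that
\[
[p](x_i)\equiv m_iw_{i-1}\pmod{(w_0,\dots,w_{i-2})}.
\]
Suppose that $w_0,\dots,w_{i-2}$ are given. Their leading terms form a regular sequence. So $MU_*[[x_1,\dots,x_{i-1}]]/(w_0,\dots,w_{i-2})$ has associated graded ring $\Lambda_{i-1}[x_1,\dots,x_{i-1}]$, and is a domain. In this domain the $p^{i-1}$ roots of $m_i$ are distinct roots of the $p$-series. Hence $m_i$ divides $[p](x_i)$ over it. Setting $x_1=\dots=x_{i-1}=0$ shows that the quotient has constant term $v_{i-1}$ modulo $I_{i-1}$. A suitable lift is $w_{i-1}$.

On $\gr U$ the element $w_i$ acts as $v_i$. Therefore $w_0,\dots,w_{k-1}$ is a regular sequence on $U$, and $\gr(U/(w)U)=\Lambda_k\otimes\bar U$. The $[p](x_i)$ are obtained from the $w_i$ by a triangular matrix with diagonal entries $m_i$. The leading form of $m_i$ is monic in $x_i$, so $m_i$ acts surjectively on $U$. It follows that $N_k=U/(w)U$, and this is free modulo $I_k$.

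The generators of $N_k$ reduce to the products of odd-degree classes in $H_*(BV)$. The element $v_i$ with $i<k$ acts on $N_k$ as $v_i-w_i\in(x_1,\dots,x_k)$, and so it acts locally nilpotently. The element $v_k$ acts injectively on $\gr N_k$. This proves (i).

The triangular matrix gives a map between the two Koszul complexes over $A$. It is invertible after $m_1\cdots m_k$ is inverted, and this product divides a lift of $e$. So a power of $e$ kills the positive Koszul homology of the $[p](x_i)$ on $U$. This gives (ii).
\end{proof}

\begin{corollary}\label{TV}
$T(V)=\varprojlim(N_k,e)$. It is free modulo $I_k$, and $\overline{T(V)}\subset T_H(V)$ is the dual of $P[1/e]\omega$. The projections $T(V)\to N_k$ are onto, and they remain onto on associated graded modules.
\end{corollary}

\begin{proof}
The first statement follows from Proposition \ref{N}(ii). On $\bar N_k$ the map $e\cap$ is dual to multiplication by $e$ on $\Omega$, so it is onto. Hence it is onto on $\gr N_k$ and on $N_k$. These modules are finite in each degree, so we may pass to the limit.
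\end{proof}

\section{From elementary abelian groups to symmetric groups}

In this section $(G,\Gamma)$ is either $(\Sigma_{p^k},GL_k)$ or $(W_k,B)$.

A transitive abelian permutation group acts regularly. If it lies in $W_k$, the blocks are the cosets of a chain of subgroups. An isomorphism of vector spaces, preserving flags in the case of $W_k$, therefore conjugates any transitive elementary abelian subgroup of $G$ to $V$. In the same way $N_G(V)/V=\Gamma$.

\begin{proposition}\label{desc}
The map $i_*:T(V)\to T(G)$ has a continuous $MU_*$-linear section, and it induces $T(V)_\Gamma\cong T(G)$. The module $T(G)$ is free modulo $I_k$. Furthermore $\overline{T(G)}$ injects into $T_H(G)$ and is dual to $P[1/e]^\Gamma\omega$. Under this duality $i_*$ corresponds to the inclusion of the invariants, and $\tr$ to the trace.
\end{proposition}

\begin{proof}
Proper subgroups of $V$ are intransitive. So Lemma \ref{tower} and the double coset formula give
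\[
\tr\circ\,i_*=\sum_{\gamma\in\Gamma}\gamma\quad\text{on }T(V).
\]
By Lemma \ref{inv}(i) there is a $z\in MU^*(BV)$ whose reduction lies in $P$ and has trace $e^N$, for some $N$. Consider the endomorphism
\[
\theta(t)=i_*(e^{-N}z\cap\tr t)=e^{-N}\Tr_V^G(z)\cap t
\]
of $T(G)$. We claim that $\theta-1$ is topologically nilpotent.

Put $u=e(\Tr_V^G(z)-e^N)$, so that $\theta-1=e^{-N-1}u\cap$. The mod $p$ reduction of $u$ vanishes on $V$ and on all intransitive subgroups. By Quillen's theorem \cite{Q} it is nilpotent. The positive-degree integral cohomology of $G$ has finite exponent, so some power $u'$ of $u$ has zero image in $H^*(BG;\Z_{(p)})$. Thus $u'$ has skeletal filtration greater than its degree $d'$.

A power of $\theta-1$ equals $e^{-N'}u'\cap$, where $e^{N'}$ has degree $d'$. Fix an even level, and let $d$ be the degree in $MU_*(BG)$ of the component of $t$ there. The component of $(e^{-N'}u')^b\cap t$ is the cap product of $u'^b$ with a class of degree $d+bd'$. The class $u'^b$ has filtration at least $b(d'+1)$, so this product vanishes for $b>d$. This proves the claim.

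Hence $\theta$ is an automorphism, $i_*$ is split surjective, and $\tr$ is split injective. By Lemma \ref{free}(i), $T(G)$ is free modulo $I_k$. The transfer embeds $\overline{T(G)}$ in $\overline{T(V)}\subset T_H(V)$, with image that of $\sum\gamma$. Together with Lemma \ref{inv}(i), this gives all the statements about $\overline{T(G)}$.

Finally, suppose that $i_*t=0$. Then $\sum\gamma t=0$. In $T(V)_\Gamma$ this implies $e^{-N}(\sum\gamma z)\cap t=0$. The operator $e^{-N}(\sum\gamma z)\cap$ commutes with $\Gamma$ and is the identity on $\gr T(V)$. So it is invertible, and $t=0$ in $T(V)_\Gamma$.
\end{proof}

\section{Generators and relations}

In this section we treat the sphere spectrum first, and then deduce the structure of $\A_k$. We use the Segal conjecture in the following form, which is due to Lin and Gunawardena for $Y=\Sph$ (see \cite[Ch.~II]{BMMS}, \cite{LR}). If $Y$ is bounded below and of finite type, there is a natural equivalence
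\[
\holim_{n\to-\infty}\Sigma^{-n}D_{\Sigma_p}(\Sigma^nY)\simeq\Sigma^{-1}Y^\wedge_p .
\]
For $Y=\Sph$ the generator $\delta$ has Hurewicz image a nonzero multiple of $\beta Q^0$.

\begin{proof}[Proof of Theorem \ref{sphere}]
The tower defining $T_\Sph(W_k)$ is the diagonal of the double tower
\[
\Sigma^{-n'}D_{\Sigma_p}\big(\Sigma^{n'}BW_{k-1}^{n\bar\rho}\big).
\]
Take the limit over $n'$ first. By induction, $T_\Sph(W_k)$ is free of rank one over $\pi_*\Sph^\wedge_p$ on a class of degree $-k$. The word $\delta^{\circ k}$ has nonzero Hurewicz image by Theorem \ref{class}(i), so it is a generator.

Thus $\tr\circ\,i_*$, formed for $W_k\subset\Sigma_{p^k}$, is multiplication by some $\lambda\in\Z_p$. If $k\ge2$, then $i_*\delta^{\circ k}$ has zero Hurewicz image by Theorem \ref{class}(iv), and so $p\mid\lambda$. On the other hand $W_k$ has index prime to $p$, so $i_*\circ\tr$ is an automorphism of $T_\Sph(\Sigma_{p^k})$. Its square is $\lambda$ times itself, so it equals $\lambda$. A pro-$p$ abelian group on which $p$ is invertible is zero.
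\end{proof}

\begin{lemma}\label{words}
The words $q^{\circ J}$ form a basis of $\T_k$ modulo $I_k$, and $\bar\T_k$ is the product of the lines spanned by their reductions.
\end{lemma}

\begin{proof}
By Theorem \ref{class}(ii), the reductions of the words are, up to nonzero scalars, the classes $y^\alpha\cap\bar\delta^{\circ k}$ with $\alpha\in\Z^k$. By Proposition \ref{desc}, $\bar\T_k$ is dual to $\F_p[y_1^{\pm1},\dots,y_k^{\pm1}]\omega$.

Suppose that $f\omega$ is annihilated by all words. Then $\bar\delta^{\circ k}$ annihilates every $y^\alpha f\omega$, so $f\cap\bar\delta^{\circ k}=0$. The words are linearly independent, so $f=0$. Hence the words span a dense subspace of $\bar\T_k$, and Theorem \ref{class}(i) gives the product decomposition.

A word that violates the inequalities of Theorem \ref{class}(i) vanishes at level $n$ in $MU$-homology as well, by connectivity. So all homogeneous sums of multiples of words converge, and Lemma \ref{free}(iii) applies.
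\end{proof}

\begin{proof}[Proof of Theorems \ref{basis} and \ref{rel}]
The statements on other weights and on the module structure are Lemma \ref{tower}, Corollary \ref{TV} and Proposition \ref{desc}. The statement on words is Lemma \ref{words}.

The split surjection $T(V)\to\A_k$ factors through $\T_k$, so $\T_k\to\A_k$ splits. Its kernel $K$ is therefore free modulo $I_k$, and $\bar K$ is the kernel of $\bar\T_k\to\bar\A_k$. By the projection formula and Theorem \ref{sphere}, $r_{a,b}$ maps to $e^ac^b\cap\delta^2=0$. So the elements $q^{\circ J}\circ r_{a,b}\circ q^{\circ J'}$ lie in $K$. Let $Z\subset\bar K$ be the closed span of their reductions, and let $Z'\subset\bar\T_k$ be the closed span of the admissible words.

On $\bar\T_2$ the class $e^ac^b$ acts as $(y_1y_2)^a(\pm y_2\pm y_1^p)^b$. By Theorem \ref{class}(ii),
\[
\bar r_{a,b}=\sum_{l=0}^b\lambda_l\ \bar q^{\,pj+b-l}\circ\bar q^{\,j+l},\qquad j=-a-b,\quad\lambda_0\ne0 .
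\]
Every inadmissible pair has the form $(pj+b,j)$ with $b\ge0$. So modulo $Z$, an inadmissible word is a combination of lexicographically smaller words. At a fixed level and in a fixed degree only finitely many words are nonzero. It follows that $Z+Z'$ is dense in $\bar\T_k$. Being compact, it is all of $\bar\T_k$.

By Theorem \ref{class}(iii), $Z'$ injects into $\bar\A_k$. Therefore $Z=\bar K$ and $Z'\cong\bar\A_k$. Parts (ii) and (iii) of Lemma \ref{free} complete the proof.
\end{proof}

\section{The excess condition in $MU_*(QS^n)$}

In this section we prove Theorem \ref{unst}. Write $\Sigma$ for $\Sigma_{p^k}$. For $n\ge1$ the spectrum $\Sigma^\infty_+QS^n$ is the free commutative ring spectrum on $S^n$, so $\alpha\iota$ may be identified with the component $\alpha_n$. We first express the excess in terms of the duality between $\bar\A_k$ and $\Delta[1/e]\omega$; compare \cite{Mu}.

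\begin{lemma}\label{exc}
The annihilator of $e^a\Delta\omega$ in $\bar\A_k$ is the closed span of the admissible $\bar q^J$ with $\ex(J)\le2a-k$.
\end{lemma}

\begin{proof}
An admissible $J$ is determined by its excess $2a'-k+1$ and the integers $t_i=pj_{i+1}-1-j_i\ge0$ for $1\le i<k$. These can be prescribed freely, and a direct calculation gives
\[
|q^J|=|e^{a'}\omega|+\sum_i2t_i(p^k-p^i).
\]
Let $C_a\subset\Delta[1/e]\omega$ be the annihilator of the kernel of evaluation at level $2a-k$. By Theorem \ref{class}(iii), that kernel is the closed span in the statement. So $C_a$ has the Poincar\'e series of $e^a\Delta\omega$.

Now $C_a$ is a $\Delta$-module, because $\Delta$ is generated by classes defined on $B\Sigma$. Hence $C_a=f\Delta\omega$ for some $f$ with the degree of $e^a$. The modules $C_{a-l}=e^{-l}C_a$ exhaust $\Delta[1/e]\omega$, so $f$ is a unit of $\Delta[1/e]$. Thus $f$ is a scalar multiple of $e^a$.
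\end{proof}

The main step is to produce torsion. Let $E$ be Morava $E$-theory of height $k$, with $E_0=W[[\nu_1,\dots,\nu_{k-1}]]$ and $\nu_0=p$. Let $\kappa:E'\to E$ be the fibre of $E\to L_{k-1}E$. The module $L_{k-1}E$ is built in finitely many steps from localizations $E[1/h]$, where $h$ is a nonempty product of the $\nu_i$. The module $\pi_*E'$ is the injective hull of the graded residue field of $E_*$, up to a shift. So for any spectrum $Y$,
\[
E'^*(Y)\cong\operatorname{Hom}_{E_*}(E_*Y,\pi_*E'),
\]
and these homomorphisms separate the elements of $E_*Y$. Here $E_*Y$ is not completed. The two maps $E'\wedge_EE'\to E'$ induced by $\kappa$ agree. Hence
\begin{equation}\label{pair}
\langle\phi,\kappa w\rangle=\pm\langle\kappa\phi,w\rangle\qquad\text{for }\phi\in E'^*Y,\ w\in E'_*Y .
\end{equation}
We call the classes $\kappa\phi\in E^*Y$ \emph{monochromatic}. When $Y$ is a space they form an ideal. The next lemma is an instance of the relation between rank and height studied by Greenlees and Strickland \cite{GS}.

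\begin{lemma}\label{rank}
If $A$ is an abelian $p$-group of rank $r<k$, then every monochromatic class $f\in E^0(BA)$ is zero.
\end{lemma}

\begin{proof}
The ring $\mathcal R=E^0(BA)=E_0[[x_1,\dots,x_r]]/([p^{a_i}](x_i))$ is local, and it is finite and free over $E_0$. By the Gysin sequences and flatness, $E[1/\nu_i]^0(BA)$ is the $(x)$-adic completion of $\mathcal R[1/\nu_i]$. The class $f$ vanishes in each of these rings. So it vanishes in $\mathcal R_{\mathfrak q}$ for every nonmaximal prime $\mathfrak q\supset(x)$.

If $\mathfrak p$ is an associated prime of $\mathcal R$, then $\dim\mathcal R/\mathfrak p=k$. So $\dim\mathcal R/(\mathfrak p,x)\ge k-r>0$, and $\mathfrak p$ lies in such a $\mathfrak q$. Thus $f$ vanishes at every associated prime.
\end{proof}

We need three results from the literature.
\begin{enumerate}
\item[(a)] A class $f\in E^0(BG)$ has a character \cite{HKR}. This is a function on the conjugacy classes of commuting $k$-tuples $\tau$ of elements of $p$-power order. It is natural in $G$, and it takes values in the union of the Drinfeld rings of level structures, which is a domain. It is equivariant for $GL_k(\Z_p)$, and it determines $f$ when $G$ is abelian.
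\item[(b)] The sum $\sum_{[\tau]}f(\tau)/|C_G(\tau)|$ lies in $E_0$. Indeed it is the inner product of $f$ with $1$ \cite{S2}.
\item[(c)] The space $K(\Z/p,k)$ is $K(j)$-acyclic for $j<k$. Its $K(k)$-cohomology is a truncated polynomial algebra of height $p$ on one even generator. The map $u_1\cdots u_k:BV\to K(\Z/p,k)$ is nonzero in reduced $K(k)$-cohomology \cite{RW}.
\end{enumerate}

\begin{lemma}\label{div}
Let $f\in E^0(B\Sigma)$ be monochromatic and vanish on all intransitive subgroups. Then the restriction of $f$ to $V$ is $e^{k-1}$ times a monochromatic class.
\end{lemma}

\begin{proof}
By Lemma \ref{rank}, $f(\tau)=0$ unless $\tau$ generates a transitive subgroup of rank $k$. Such a subgroup has order $p^k$, so it is conjugate to $V$ and $\tau$ is a basis of it. These tuples form one conjugacy class, with centralizer of order $p^k$. By (b), the value of $f$ on this class lies in $p^kE_0$.

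Let $\mathcal O$ be the quotient of $E^0(BV)$ by the kernel of evaluation at a basis of $V$. By (a) it is a domain, and it does not depend on the basis. We normalize $e$ to have degree $0$. Over $\mathcal O$ the $p$-series is a unit times $\prod_\chi(x-x_\chi)$, where $x_\chi$ runs over the Euler classes of the characters of $V$. Comparing linear terms gives $p\in e\mathcal O$.

By (c), the augmentation ideal of $E^0(K(\Z/p,k))$ has one generator. Let $g\in E^0(BV)$ be its pullback. By (c) again, $g$ is monochromatic and nonzero. By Lemma \ref{rank} it vanishes on the tuples that are not bases, so it is nonzero in $\mathcal O$. The $p$th power map of $K(\Z/p,k)$ is null, and this gives $pg\in(g^2)$. Hence $p\in g\mathcal O$.

So there is an $h\in E^0(BV)$ with $f=e^{k-1}gh$ in $\mathcal O$. Both sides vanish on the tuples that are not bases. They are therefore equal in $E^0(BV)$.
\end{proof}

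\begin{proposition}\label{tors}
Let $s:B\Sigma_+\to B\Sigma^{\bar\rho}$ be the zero section. If $t\in N_k$ and $e^{k-1}\cap t=0$, then $s_*i_*t$ is killed by a power of $v_k$.
\end{proposition}

\begin{proof}
By Proposition \ref{N} and Landweber exactness, a power of $e$ kills $E[1/h]_*(BV)$ for each $h$ as above. Hence a power of $e$ kills $(L_{k-1}E)_*(BV)$. The class $t$ is divisible by every power of $e$. So its image in $E_*(BV)$ is $\kappa w$ for some $w\in E'_*(BV)$.

Let $\phi\in E'^*(B\Sigma^{\bar\rho})$, and put $f=s^*\kappa\phi$. If $f$ has odd degree then $i^*f=0$. Otherwise Lemma \ref{div} applies to $f$, because $s$ is null over intransitive subgroups. In either case $i^*f=e^{k-1}\kappa\psi$ for some $\psi$. Using \eqref{pair} twice, we get
\[
\langle\phi,s_*i_*t\rangle=\pm\langle i^*f,w\rangle=\pm\langle\kappa\psi,e^{k-1}\cap w\rangle=\pm\langle\psi,e^{k-1}\cap t\rangle=0 .
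\]
So $s_*i_*t$ vanishes in $E_*(B\Sigma^{\bar\rho})$.

The classes $t$ in the statement form a subcomodule of $MU_*(BV)$, namely the intersection of $N_k$ with the kernel of the map to $MU_*(BV^{2(k-1)\bar\rho})$. Let $C$ be its image under $s_*i_*$. By Landweber exactness and what we have just proved, $E_*\otimes_{MU_*}C=0$. A comodule with this property is $v_k$-power torsion \cite{JY}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unst}]
Let $K\subset\A_k$ consist of the $\alpha$ for which $\alpha_n$ is $v_k$-power torsion, and give $K$ the induced filtration. We claim that
\[
\gr K=\Lambda_k\otimes\operatorname{Ann}(e^a\Delta\omega),\qquad a=k+(n-1)/2 .
\]
By Lemma \ref{exc}, this annihilator is the closed span of the admissible $\bar q^J$ with $\ex(J)<n+k$. So the claim shows that $\A_k/K$ is free modulo $I_k$ with the stated basis, and its part in filtration $0$ gives the last assertion of the theorem. By the Thom isomorphism it suffices to prove the claim for $n=1$.

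Let $K_V$ be the kernel of the map $T(V)\to N_k$ given by $t\mapsto e^{k-1}\cap t_0$. By Corollary \ref{TV},
\[
\gr K_V=\Lambda_k\otimes\operatorname{Ann}(e^{k-1}LP\omega).
\]
Proposition \ref{tors} says that $i_*K_V\subset K$. By Proposition \ref{desc} and Lemma \ref{inv}(ii), $i_*$ maps $\gr K_V$ onto $\Lambda_k\otimes\operatorname{Ann}(e^k\Delta\omega)$. This proves one inclusion.

For the other, note that $\bar\rho$ has a complex structure over $V$, since $p$ is odd. Its Euler class $\eta$ reduces to a nonzero multiple of $L^{(p-1)/2}$. Let $\alpha\in K$. The Thom isomorphism identifies $\tr(\alpha_1)$ with $\eta\cap(\tr\alpha)_0$, which lies in $N_k$. By Theorem \ref{jw} and Proposition \ref{N}, $N_k$ is a submodule of $MU_*(BV)$ without $v_k$-torsion. So $\eta\cap(\tr\alpha)_0=0$.

Pass to leading terms, and recall that $\tr$ is dual to the trace. We find
\[
\gr K\subset\Lambda_k\otimes\operatorname{Ann}\big(\Tr_{GL_k}(L^{(p+1)/2}P)\,\omega\big).
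\]
As $(p+1)/2\le p-1$, Lemma \ref{inv}(iii) shows that this trace ideal contains $e^k\Delta$. This proves the claim.
\end{proof}

\begin{remark}
The torsion is new in each length $k\ge3$. By the theorem, an operation of length $k-1$ which sends $\iota$ to a $v_{k-1}$-power torsion class has a reduction that vanishes in degree $n+k-3$. The same is then true of its composite with any further operation. The torsion in length $k$, however, includes classes of excess $n+k-2$.
\end{remark}

\section{Infinite loop spaces of spectra with even cells}

In this section we prove Theorem \ref{nogo}. Let $Z$ be the fibre of the unit $\Sph\to MU$. It has cells in positive odd degrees, and $Z\to\Sph$ is zero in $MU$-homology. We write $\#$ for the composition product in $H_*(QS^0)$; indecomposables are taken with respect to the loop sum $*$.

\begin{lemma}\label{lift}
Every primitive of odd degree in $H_*(Q_0S^0)$ comes from $H_*(\Omega^\infty Z)$.
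\end{lemma}

\begin{proof}
Consider the Eilenberg--Moore spectral sequence of $\Omega^\infty Z\to Q_0S^0\to\Omega^\infty_0MU$. The cohomology of the base is polynomial on even generators \cite{W}. So the Hopf kernel $K$ of the map $H^*(\Omega_0^\infty MU)\to H^*(Q_0S^0)$ is polynomial. Let $C$ be its Hopf cokernel.

The $E_2$ term is $C\otimes\operatorname{Tor}_K(\F_p,\F_p)$ \cite{MS}. It is generated in filtrations $0$ and $-1$, so the spectral sequence collapses, and $C$ injects into $H^*(\Omega^\infty Z)$. Dually, $H_*(\Omega^\infty Z)$ maps onto the Hopf kernel of $H_*(Q_0S^0)\to H_*(\Omega_0^\infty MU)$. This kernel contains the odd primitives.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nogo}]
Let $X$ be the cofibre of $Z^{\wedge3}\to\Sph$, and let $X'=\Sph\vee\Sigma Z^{\wedge3}$. The extension of comodules
\[
0\to MU_*\to MU_*X\to MU_*(\Sigma Z^{\wedge3})\to0
\]
is pulled back from the corresponding extension for $MU_*MU$, along the zero map $MU_*(\Sigma Z^{\wedge3})\to MU_*(\Sigma Z)$. So it splits, and $MU_*X\cong MU_*X'$.

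Take an admissible $J$ of length three and positive excess. The class $\bar q^J[1]$ is indecomposable in $H_*(QS^0)$ \cite{CLM}. By Proposition \ref{desc} it comes from $\bar N_3\subset H_*(BV)$, so it is a combination of classes $\beta Q^i[1]\mathbin{\#}\beta Q^j[1]\mathbin{\#}\beta Q^l[1]$. At least one of these is indecomposable.

Let $a_i$ be the primitive congruent to $\beta Q^i[1]*[-p]$ modulo decomposables. The product $\#$ passes to indecomposables, so $a_i\mathbin{\#}a_j\mathbin{\#}a_l\ne0$. By Lemma \ref{lift} and the smash product pairing, this class comes from $H_*(\Omega^\infty Z^{\wedge3})$. It therefore vanishes in $H_*(\Omega^\infty X)$.

So the Serre spectral sequence of $Q_0S^0\to\Omega^\infty_0X\to\Omega^\infty\Sigma Z^{\wedge3}$ does not collapse. Its $E^2$ term is $H_*(\Omega_0^\infty X')$, which is of finite type. Hence some Betti number of $\Omega_0^\infty X$ is smaller than that of $\Omega_0^\infty X'$.
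\end{proof}

\section*{Appendix. The prime $2$}

Theorems \ref{sphere}, \ref{basis} and \ref{rel} hold for $p=2$ as stated. Their proofs do not use Theorem \ref{jw}, and only two changes are needed in Sections 1--4.

First, $\beta Q^j$ is to be read as $Q^{2j-1}$. Admissibility of $Q^{2j_1-1}\cdots Q^{2j_k-1}$ is the condition $j_i<2j_{i+1}$. The operation $Q^{2j-1}$ is nonzero on the fundamental class of degree $n$ exactly when $2j>n$; its value may be a square. With this reading Theorem \ref{class} remains true, part (iv) being $Q^{-1}Q^{-1}=0$.

Second, $H^*(BV)=\F_2[u_1,\dots,u_k]$, and we put $x_i=u_i^2$. We define $\Omega$ to be the quotient of $H^*(BV)$ by the images of the derivations $\partial/\partial u_i$. This quotient carries an action of $GL_k$, and it is free over $P$ on the invariant class $u_1\cdots u_k$. It is dual to the span of the products of odd-degree homology classes. These are the only properties of $\Omega$ used in Sections 2--4.

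We make no claim about Theorems \ref{unst} and \ref{nogo} for $p=2$.

\end{document}
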